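\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand\AA{\mathbb{A}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\GG{\mathcal{G}}
\newcommand\VV{\mathcal{V}}
\newcommand\CC{\mathcal{C}}
\newcommand\LL{\mathcal{L}}
\newcommand\MM{\mathcal{M}}
\newcommand\fo{\mathfrak{o}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fe{\mathfrak{e}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fN{\mathfrak{N}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\bc{\mathbf{c}}
\newcommand\bh{\mathbf{h}}
\newcommand\bs{\mathbf{s}}
\newcommand\bt{\mathbf{t}}
\newcommand\bu{\mathbf{u}}
\newcommand\bv{\mathbf{v}}
\newcommand\bbe{\boldsymbol{\beta}}
\newcommand\ve{\varepsilon}
\renewcommand\d{\,\mathrm{d}}
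\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\n}{N}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{Manin's conjecture for rational quartic del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Manin--Peyre conjecture is proved for every non-singular quartic del Pezzo surface that is rational over a number field. If the surface contains a line over the ground field, the asymptotic formula holds with all of its lower order logarithmic terms and a power saving.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\subset\PP^4$ be a non-singular intersection of two quadrics over a number field $k$, so that $X$ is a del Pezzo surface of degree $4$. Write $U$ for the complement of its $16$ geometric lines and $\rho$ for the rank of $\Pic X$. Given an anticanonical height $H$, put
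$$
N_{U,H}(B):=\#\{x\in U(k):H(x)\leq B\}.
$$
When $X(k)\neq\emptyset$, Manin's conjecture \cite{FMT} asserts that
\begin{equation}\label{manin}
N_{U,H}(B)\sim c_{X,H}B(\log B)^{\rho-1},
\end{equation}
with the constant $c_{X,H}$ defined by Peyre \cite{P}.

De la Bret\`eche and Browning \cite{BB} proved \eqref{manin} over $\QQ$, for one choice of height, on the surface
\begin{equation}\label{example}
x_0x_1-x_2x_3=x_0^2+x_1^2+x_2^2-x_3^2-2x_4^2=0.
\end{equation}
Here $\rho=5$, and their error term is $O(B(\log B)^4/\log\log B)$. Tanimoto's recent account \cite{T} lists this as the only del Pezzo surface of degree at most $4$ for which the conjecture is known over a number field. For quartic surfaces over $\QQ$ with a rational point and a conic, Browning and Sofos \cite{BS} have determined the order of magnitude of $N_{U,H}(B)$, building on lower bounds of Frei, Loughran and Sofos \cite{FLS}. More is known in degree $5$, through work of de la Bret\`eche \cite{B5}, Bernert and Derenthal \cite{BD}, and Heath-Brown and Loughran \cite{HBL}. Over function fields, versions of the conjecture have been proved for split quartic surfaces by Das, Lehmann, Tanimoto and Tosteson \cite{DLTT}, and for certain blow-ups of quadrics by Tanimoto \cite{T}.

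We shall assume that $H$ comes from an adelic metric which is \emph{admissible}. This means that it is locally constant at the finite places and locally Lipschitz at the infinite ones. The usual height on $\PP^4$ is of this kind, whichever archimedean norms are used.

\begin{theorem}\label{t1}
Suppose that $X$ is $k$-rational. Then for any $\ve>0$ we have
$$
N_{U,H}(B)=c_{X,H}B(\log B)^{\rho-1}+O\big(B(\log B)^{\rho-2+\ve}\big),
$$
where $c_{X,H}$ is Peyre's constant.
\end{theorem}

\begin{theorem}\label{t2}
Suppose that $X$ contains a line defined over $k$. Then there is a real polynomial $P$ of degree $\rho-1$, with leading coefficient $c_{X,H}$, such that
$$
N_{U,H}(B)=BP(\log B)+O(B^{1-\delta}),
$$
where $\delta>0$ depends only on $[k:\QQ]$.
\end{theorem}

Theorem \ref{t2} applies to \eqref{example}. More generally it applies to the blow-up of $\PP^2$ in any Galois stable set of five points in general position, so that every rank $2\leq\rho\leq6$ occurs. By partial summation, the height zeta function of $U$ then continues meromorphically to $\Re s>1-\delta$, its only pole being one of order $\rho$ at $s=1$. Theorem \ref{t1} also covers surfaces which contain neither a line nor a conic. Among them are the blow-ups of a non-split quadric in a general point of degree $4$, for which Tanimoto \cite{T} asks whether an analytic treatment is possible.

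We now describe the proof. Following Peyre \cite{P2}, we sort the rational points by their heights with respect to all divisor classes. The resulting cone is cut into $2^{\rho-1}$ chambers. In each chamber we describe $X$ through a group quotient of a form of $(\PP^1)^n$, with $n\in\{2,3,5\}$, and this turns the problem into one about lattices of rank two. The subdivision extends Salberger's device, used in \cite{BB}, of choosing the better of two conic fibrations. For $n=2$ it amounts to the pair of contractions used in \cite{T}. For $n=5$ it is suggested by the description of $X$ as a moduli space of parabolic bundles, for which see \cite{HHZ}.

The geometry of numbers suffices in the interior of each chamber, and this gives Theorem \ref{t1}. All the chambers meet along a central ray, where each lattice has only $O(1)$ points in the relevant region. This is the range that is discarded in \cite{BB}, at the cost of the error term quoted above, and it has to be evaluated if one wants a power saving. When $X$ contains a line we find that the lattices fill out closed orbits of $\SL_2(k\otimes\RR)$ in an arithmetic quotient of $\SL_2(L\otimes\RR)$, for a quintic algebra $L$. A theorem of Einsiedler, Margulis and Venkatesh \cite{EMV} then shows that they equidistribute at a polynomial rate. We have not attempted to compute the resulting value of $\delta$.

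Our results fall short of the conjecture for all quartic del Pezzo surfaces, since minimal surfaces have no parametrisation of the kind used here. Nor do we obtain a power saving for rational surfaces without a line, where the group that acts is a torus or is trivial.

\begin{notat}
We write $\fo$ for the integers of $k$, $\AA$ for its ad\`eles and $\AA_f$ for its finite ad\`eles. Absolute values, and the distances derived from them, are normalised so that the product formula holds. The norm of a prime $\fp$ of $k$ is denoted by $q$. For a group $G$ we put $[G]:=G(\AA)/G(k)$, and $\langle\bs\rangle$ is the sum of the entries of a vector $\bs$. The letters $A$ and $\delta$ denote a large and a small positive constant. They depend only on $[k:\QQ]$ and may change from line to line. Implied constants may depend on $k,X,H,\ve$ and on choices made once and for all.
\end{notat}

\section{Technical results}\label{s:tech}

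Let $L=L_1\times\dots\times L_r$ be an \'etale $k$-algebra of degree $n\leq5$, where $L_j$ is a field of degree $n_j$ over $k$. Put $Y:=R_{L/k}\PP^1$ and $\GG:=R_{L/k}\PGL_2$. The index $j$ will refer to the factors of $L$, and the index $i$ to the coordinates $y_1,\dots,y_n$ of a point of $Y_{\bar k}=(\PP^1)^n$.

\subsection{Counting points on the projective line}

Let $K=L_j$. For $\gamma\in\PGL_2(\AA_K)$ and $y=[\bv]\in\PP^1(K)$, define
$$
H_\gamma(y):=\frac{\|\gamma\bv\|^2}{|\det\gamma|},\qquad
\lambda(\gamma):=\min\Big\{1,\min_yH_\gamma(y)\Big\}.
$$
Here $\|\cdot\|$ is the product of the maximum norms at the finite places and the normalised Euclidean norms at the infinite places.

\begin{lemma}\label{l:gap}
At most one point has $H_\gamma(y)<1$, and at least one has $H_\gamma(y)\ll1$. The number of points with $H_\gamma(y)\leq R$ is $O(1+R)$. These estimates are uniform in $\gamma$.
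\end{lemma}

\begin{proof}
If $y\neq y'$, the product over all places of the chordal distances between $\gamma y$ and $\gamma y'$ is $(H_\gamma(y)H_\gamma(y'))^{-1/2}$. Each distance is at most $1$, which gives the first claim. It also follows that the points $\gamma y$ with $H_\gamma(y)\leq R$ are $R^{-1}$-separated at a fixed infinite place, which gives the third. The second is Minkowski's theorem.
\end{proof}

For $\gamma\in\GG(\AA)$ and $y\in Y(k)$, let $\bs(\gamma,y)\in\RR^r$ be the vector formed by the logarithms of these heights for the $r$ factors. Let $\lambda_j(\gamma)$ be the value of $\lambda$ for the $j$th factor.

Let $\fb$ be an ideal of $\OO_L$ and let $z\in\PP^1(\OO_L/\fb)$. We define $\gamma_{z,\fb}\in\GG(\AA_f)$ to be trivial away from $\fb$. At $\mathfrak P^m\|\fb$ it is an integral automorphism taking $z$ to $0$, followed by division by the $m$th power of a uniformiser. Let $e\leq m$ be maximal with $\gamma y\equiv z\bmod\mathfrak P^e$. On replacing $\gamma$ by $\gamma_{z,\fb}\gamma$, the prime $\mathfrak P$ multiplies the height of $y$ by
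\begin{equation}\label{shift}
(\n\mathfrak P)^{m-2e}.
\end{equation}
Ideals of $\fo$ will be identified with their extensions to $\OO_L$ in this notation.

Let $M\geq2$. We say that a function $\psi(w,\bs)$ on $Y(\AA)\times\RR^r$ has \emph{complexity} $M$ if the following hold. It depends on the finite part of $w$ only modulo an ideal $\fn\subset\fo$ of norm at most $M$. It vanishes unless $|s_j|\leq\log M$ for all $j$. Finally, it is bounded by $M$ and is $M$-Lipschitz in $(w_\infty,\bs)$. Fix a dense open set $Y^\circ\subset Y$ and put
\begin{align*}
\Sigma(\gamma;\psi,\bu)&:=\sum_{y\in Y^\circ(k)}e^{-\langle\bs(\gamma,y)\rangle}\psi\big(\gamma y,\bs(\gamma,y)-\bu\big),\\
I(\psi)&:=2^{-r}\int_{Y(\AA)}\int_{\RR^r}\psi\d\bs\d\tau_Y,
\end{align*}
where $\tau_Y$ is Peyre's Tamagawa measure for the height $e^{\langle\bs(1,y)\rangle}$.

\begin{lemma}\label{l:count}
Let $\psi$ have complexity $M$ and let $\bu\in\RR_{\geq0}^r$. Put $R_j:=e^{u_j}\lambda_j(\gamma)$. Then
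$$
\Sigma(\gamma;\psi,\bu)=I(\psi)+O\big(M^A\max_jR_j^{-\delta}\big).
$$
If $\int\psi\d s_j$ vanishes identically for some $j$, then $\Sigma(\gamma;\psi,\bu)\ll M^AR_j^{-\delta}$.
\end{lemma}

\begin{proof}
Suppose first that $L=K$ is a field, of degree $\nu$ over $\QQ$, and drop the index $j$. We allow the omitted points to be any set $\mathcal E$ whose representatives in $K^2\cong\QQ^{2\nu}$ lie on a hypersurface of bounded degree. Both $\Sigma$ and $I$ are $O(M^A)$ by Lemma \ref{l:gap}, so we may assume that $R$ exceeds a large power of $M$. One point contributes $O(M^2e^{-u})$, so we may assume that $H_\gamma(y)\geq1$ outside $\mathcal E$. We may also assume that $\psi$ is supported on one class $z$ modulo $\fn$.

Lift $\gamma$ to a matrix with $|\det\gamma|=e^{-u}$, and let $\mathsf L:=\gamma_\infty(K^2\cap\gamma_f^{-1}\widehat\OO_K^2)$. This lattice has covolume a constant multiple of $e^{-u}$, and its first minimum is $\gg(e^{-u}\lambda(\gamma))^{1/2\nu}$. As $\mathsf L$ is an $\OO_K$-module, its first $\nu$ minima have the same order, and so do its last $\nu$. By Minkowski's second theorem they are therefore all $O(R^{-1/2\nu})$.

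Let $\fc$ run over fixed representatives of the ideal classes. Each $y$ is represented by a primitive vector $\bv$ of exactly one $\fc\mathsf L$, unique up to units, and $H_\gamma(y)=e^u\|\bv\|_\infty^2/\n\fc^2$. The congruence says that $\bv\in\fc\mathsf L_z$, for a lattice $\fn\mathsf L\subset\mathsf L_z\subset\mathsf L$. We take a smooth partition of unity for the action of the units and apply M\"obius inversion. The sum becomes
$$
e^{-u}\sum_{\fc}\sum_{\fd}\mu(\fd)\sum_{\bv\in\fc(\mathsf L_z\cap\fd\mathsf L)}f_\fc(\bv),
$$
in which the vectors representing $\mathcal E$ are left out. The function $f_\fc$ does not depend on $\gamma$ or $u$. Its size, its Lipschitz constant and the radius of its support are $O(M^A)$.

Let $D$ be a small power of $R$. For $\n\fd\leq D$ we replace the inner sum by $\int f_\fc$ divided by the covolume. The total error is $O((MD)^AR^{-1/2\nu})$. This bound also covers the omitted vectors, as one sees by counting the zeros of a polynomial in a box with respect to a reduced basis. For $\n\fd>D$, a point $y\notin\mathcal E$ occurs only through ideals $\fb$ with $1\leq H_\gamma(y)\leq Me^u\n(\fd\fb)^{-2}$. By Lemma \ref{l:gap} these terms contribute $O(M^A/D)$, and so does the completion of the sum over $\fd$ in the main term.

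The index of $\mathsf L_z\cap\fd\mathsf L$ in $\mathsf L$ does not depend on $z$ or $\gamma$. In polar coordinates the main term is thus $I(\psi)$ times a constant depending at most on $K$ and $\fn$. On summing over $z$ and letting $u\to\infty$ with $\gamma=1$, we see from Schanuel's theorem \cite{Sch}, in the form given by Peyre \cite{P}, that this constant is $1$.

For general $L$ we sum over the $j$th component of $y$ first. The corresponding fibre of $Y^\circ$ is empty or is the complement of a set $\mathcal E$ as above. The other components have total weight $O(M^A)$, by Lemma \ref{l:gap}. This proves the second assertion. The first follows by induction on $r$, using the image of $Y^\circ$ in the remaining factors.
\end{proof}

\subsection{Non-divergence}

We embed $\PGL_2$ diagonally in $\GG$. Given a generator $\theta$ of $L$, let $P_\theta\subset\GG$ be the group of the transformations
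$$
g(a,\bc):y\mapsto a(y+c_0+c_1\theta).
$$
It has right Haar measure $|a|^2\d^\times a\d\bc$. The next result is proved by the averaging method of Eskin, Margulis and Mozes \cite{EMM}. We put $\vartheta:=1/40$.

\begin{lemma}\label{l:nondiv}
Uniformly for $\xi\in\GG(\AA_f)$ and $a\in\AA^\times$, we have
$$
\int_{[\PGL_2]}\lambda_j(\xi g)^{-\vartheta}\d g\ll1,\qquad
\int_{(\AA/k)^2}\lambda_j(g(a,\bc))^{-\vartheta}\d\bc\ll1+|a|^{-n_j\vartheta}.
$$
\end{lemma}

\begin{proof}
Fix an infinite place $v$ of $k$ and a large real number $T$. Let $\mathcal A$ be the operator which averages left translates by the elements $y\mapsto T(y+c)$ of $\PGL_2(k_v)$, for $|c|_v\leq1$. Such an element multiplies $H_\gamma(y)$ by at least $T\prod_{w\mid v}|\alpha_w+c\beta_w|_w^2$, where $(\alpha_w,\beta_w)$ is a unit vector representing $\gamma_wy$. The product involves at most ten squares of ordinary absolute values. Moreover $\int|\alpha+c\beta|^{-1/2}\d c\ll1$ for any complex unit vector $(\alpha,\beta)$. By H\"older's inequality, $\mathcal A$ therefore multiplies $H_\gamma(y)^{-\vartheta}$ by $O(T^{-\vartheta})$. We fix $T$ so that this factor is at most $1/2$.

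If $\lambda_j(\gamma)$ is small enough, Lemma \ref{l:gap} shows that a single point realises the minimum for all the translates. Otherwise $\lambda_j\gg1$ for all of them. Hence $f:=\lambda_j^{-\vartheta}$ satisfies $\mathcal Af\leq f/2+O(1)$, and so $\mathcal A^mf\leq2^{-m}f+O(1)$ uniformly in $m$.

The measure in the first integral is preserved by $\mathcal A$. We apply this to $\min\{f,R\}$, and let first $m$ and then $R$ tend to infinity. In the second integral $\mathcal A$ has the effect of replacing $a$ by $Ta$, so it suffices to treat $|a|\leq1$. In that case the definition of the height gives $\lambda_j(g(a,\bc))=|a|^{n_j}$.
\end{proof}

\subsection{Equidistribution of closed orbits}

We recall \cite[Theorem 1.3]{EMV}. Let $\mathsf G$ be the group of real points of a semisimple $\QQ$-group and let $\Gamma$ be a congruence subgroup. Let $\mathsf H\subset\mathsf G$ be connected and semisimple without compact factors, and assume that its Lie algebra has trivial centraliser in that of $\mathsf G$. Then there are $\delta_0,d_0>0$ depending only on $\mathsf G,\mathsf H$, and $V_0$ depending also on $\Gamma$, with the following property. For any closed orbit $\mathsf Hx\subset\mathsf G/\Gamma$ and any $V\geq V_0$, there is a group $\mathsf H\subseteq\mathsf S\subseteq\mathsf G$ such that $\mathsf Sx$ is closed, of volume at most $V$, and
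\begin{equation}\label{emv}
\Big|\int_{\mathsf Hx}F-\int_{\mathsf Sx}F\Big|\leq V^{-\delta_0}\mathcal S_{d_0}(F)
\end{equation}
for all $F\in C_c^\infty(\mathsf G/\Gamma)$. The integrals refer to the invariant probability measures. The norm $\mathcal S_{d_0}$ is an $L^2$-Sobolev norm of degree $d_0$, with a weight of polynomial growth in the cusp.

\begin{lemma}\label{l:equi}
Let $\theta$ generate $L$. Let $\fm\subset\fo$ be composed of primes $\fp$ for which $\fo_\fp[\theta]$ is finite \'etale, and let $z\in\PGL_2(\fo/\fm)\theta$. If $\psi$ has complexity $M$, then the mean of $\Sigma(\gamma_{z,\fm}g;\psi,\mathbf0)$ over $g\in[\PGL_2]$ is
$$
I(\psi)+O\big(M^A(\n\fm)^{-\delta}\big).
$$
\end{lemma}

\begin{proof}
\emph{Step 1: functions of level one.} Let $f$ be a function of complexity $M$ on $Y(k_\infty)\times\RR^r$, and put
$$
F(\gamma):=\sum_{y\in Y(k)}f(\gamma y,\bs(\gamma,y)).
$$
Let $\gamma'=\gamma_{z',\fb}$ with $\n\fb\leq M$. We claim that the mean of $F(\gamma'\gamma_{z,\fm}g)$ is
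\begin{equation}\label{level1}
I(e^{\langle\bs\rangle}f)+O\big(M^A(\n\fm)^{-\delta}\big).
\end{equation}

Take $\mathsf G=\SL_2(L_\infty)$ and $\mathsf H=\SL_2(k_\infty)$, which satisfy the hypotheses above. For $\xi\in\GG(\AA_f)$ put
$$
\Gamma_\xi:=\SL_2(L)\cap\xi^{-1}\SL_2(\widehat\OO_L)\xi.
$$
By finiteness of class numbers and weak approximation at infinity, our mean is a convex combination of means of $F(h\xi)$ over $h\in\mathsf H/(\mathsf H\cap\Gamma_\xi)$. Here $\xi=\gamma'\gamma_{z,\fm}g$ with $g\in\PGL_2(\AA_f)$. For the same reasons $\xi\in\PGL_2(\widehat\OO_L)\xi_0\zeta_f$, where $\xi_0$ lies in a fixed finite set, $\zeta\in\GG(k)$, and $\zeta_\infty^{-1}$ lifts to an element $x\in\mathsf G$. Then $F(h\xi)=F(hx\xi_0)$ and $x\Gamma_{\xi_0}x^{-1}=\Gamma_\xi$. We are thus dealing with a closed orbit $\mathsf Hx$ in one of finitely many spaces $\mathsf G/\Gamma_{\xi_0}$.

By Lemma \ref{l:gap} we have $F\ll M^A$, and $F$ is supported on the compact set where $\lambda_j\geq1/M$ for all $j$. By reduction theory this set has representatives in $\mathsf G$ with entries $O(M^A)$. Smoothing $f$ at a scale $\eta$ changes $F$ by $O(\eta M^A)$ and produces a function of Sobolev norm $O((M/\eta)^A)$.

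The mean of $F$ over $\mathsf G/\Gamma_{\xi_0}$ is $I(e^{\langle\bs\rangle}f)$. Indeed, both expressions define invariant measures on the homogeneous space $Y(k_\infty)\times\RR^r$ of $\mathsf G$, so they are proportional. On translating $f$ by $\bu$ and letting every $u_j\to\infty$, Lemma \ref{l:count} and dominated convergence show that they are equal. Hence \eqref{level1} follows from \eqref{emv} once we know that
\begin{equation}\label{volume}
\vol(\mathsf Sx)\gg M^{-A}\n\fm
\end{equation}
for every intermediate group $\mathsf S\neq\mathsf G$ whose orbit is closed and of finite volume.

\emph{Step 2: intermediate groups.} We may assume that $\mathsf S$ is connected. The adjoint action of $\mathsf H$ generates all $k_\infty$-linear endomorphisms of $\mathfrak{sl}_2(k_\infty)$. Thus the Lie algebra of $\mathsf S$ is $\mathfrak{sl}_2\otimes R$, for a $k_\infty$-module $R\subset L_\infty$ which contains $1$ and is closed under multiplication. Hence $\mathsf S=\SL_2(R)$. By the Borel density theorem $\mathsf S\cap\Gamma_\xi$ spans $M_2(R)$. It follows that $R=L'_\infty$ for one of the finitely many proper $k$-subalgebras $L'$ of $L$.

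By strong approximation, $\vol(\mathsf Sx)$ is inversely proportional to the volume of
$$
\mathcal K:=\SL_2(\AA_{L',f})\cap\xi^{-1}\SL_2(\widehat\OO_L)\xi.
$$
Normalise the local measures so that the integral points have volume $1$. Every compact subgroup then has volume at most $1$. Removing $\gamma'$ from $\xi$ changes $\vol\mathcal K$ by a factor of at most $M^A$, while conjugation by $\PGL_2(\AA_f)$ preserves volumes. We may therefore suppose that $\xi=\gamma_{\theta,\fm}$.

Since $L'\neq L$, there is a factor $K$ of $L'$ all of whose $k$-embeddings have at least two extensions to $L$. Let $\fp^m\|\fm$, and let $h\in\SL_2(K\otimes k_\fp)$ lie in the corresponding component of $\mathcal K$. Let $\OO$ be the ring of integers of an unramified splitting field of $L\otimes k_\fp$. Every conjugate of $h$ preserves $\OO(\theta_i,1)+\fp^m\OO^2$ for two values of $i$. As the $\theta_i$ are distinct modulo $\fp$, these two lattices have sum $\OO^2$. Hence $h$ is integral. The translations by representatives of $\fo/\fp^m$ lie in distinct cosets of this component of $\mathcal K$, which therefore has volume at most $q^{-m}$. This proves \eqref{volume}, and with it \eqref{level1}.

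\emph{Step 3: congruence conditions.} The function $e^{-\langle\bs\rangle}\psi$ is a sum of $O(M^A)$ functions $\mathbf1_{w\equiv z'\bmod\fn}\,f$, with $f$ of level one and complexity $O(M^A)$. Put $\fN:=\fn\OO_L$. For an ideal $\fb$ of $\OO_L$, let $\mathbf l(\fb)\in\RR^r$ consist of the logarithms of the norms of its components. We have
$$
\mathbf1_{\gamma y\equiv z'\bmod\fn}\,f(\gamma y,\bs(\gamma,y))
=\sum_{\fe\mid\fN}\sum_{\fd\mid\fN^\infty}\mu(\fe)
f\big(\gamma y,\bs(\gamma_{z',\fN/\fe}\gamma,y)+\mathbf l(\fN\fe\fd^2)\big).
$$
In view of \eqref{shift}, this reduces to the fact that for $0\leq e\leq m$ the series
$$
\big(T^{2m-2e}-T^{2m-2\min\{e,m-1\}}\big)(1+T^2+T^4+\cdots)
$$
equals $1$ if $e=m$ and $0$ otherwise.

Now sum over $y$ with $\gamma=\gamma_{z,\fm}g$. The term indexed by $\fe,\fd$ is $O(M^A)$, and it vanishes unless $\lambda_j(\gamma_{z',\fN/\fe}\gamma)\ll M^A(\n\fd)^{-1/5}$ for some $j$. By Lemma \ref{l:nondiv}, the terms with $\n\fd>D$ have total mean $O(M^AD^{-\delta})$. We apply \eqref{level1} to the other terms, with $D$ a small power of $\n\fm$. The main terms combine correctly, since
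$$
\sum_{\fe,\fd}\frac{\mu(\fe)}{\n(\fN\fe\fd^2)}=\frac1{\#\PP^1(\OO_L/\fN)}.
$$
This proves the lemma when $Y^\circ=Y$.

\emph{Step 4: the omitted points.} It is understood in the statement that $Y^\circ$ is stable under $\PGL_2$, so that the mean makes sense. The omitted points are then sent into $(Y\setminus Y^\circ)(k_v)$ at a fixed infinite place $v$. Their contribution is majorised by the full sum for a non-negative function $\psi'$ supported within distance $\eta$ of this set. We may take $\psi'$ to have complexity $O((M/\eta)^A)$ and $I(\psi')\ll M^A\eta^\delta$. We finish by applying the case already proved, with $\eta$ a small negative power of $\n\fm$.
\end{proof}

\section{Parametrisation of the surface}\label{s:par}

From now on $X$ is $k$-rational. This is automatic if $X$ contains a line over $k$. By a theorem of Iskovskikh \cite{I}, the surface $X$ is not minimal.

\subsection{Markings}

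We use the classical description of $\Pic X_{\bar k}$, as in \cite{M}. The ten classes of conics can be written $(-K_X\pm D_i)/2$, where $D_1,\dots,D_5$ are orthogonal to $K_X$ and to each other, and $D_i^2=-4$. A line is determined by its intersection numbers with the $D_i$. These run over the $16$ vectors in $\{\pm1\}^5$ with a given product, and two lines are skew exactly when their vectors differ in two places. The Galois group acts on the $D_i$ by signed permutations.

Number the $D_i$ so that those which are not conjugate to their negatives are $D_1,\dots,D_n$. If the indices $1,\dots,n$ form $r$ orbits then $\rho=r+1$. Consider a Galois stable set of $l\geq1$ skew lines. The sum of their vectors has squared length $l(l+4)$, and only its first $n$ entries can be non-zero. Hence
\begin{equation}\label{skew}
l(l+4)\leq nl^2,
\end{equation}
with equality if the vectors agree in their first $n$ entries. Since $X$ is not minimal, we have $n\geq2$.

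A \emph{marking} is one of the $2^r$ choices of signs which make the set $\{D_1,\dots,D_n\}$ Galois stable. We call it \emph{even} if there is a line whose first $n$ entries are $1$, and \emph{odd} otherwise. All markings are even if $n\leq4$. If $n=5$, then reversing every sign changes the parity. For an even marking the lines just described are skew. By the case of equality in \eqref{skew} they form a single orbit, of size $4/(n-1)$. It follows that $n\in\{2,3,5\}$, and that $X$ contains a line over $k$ if and only if $n=5$.

Fix a marking and let $L$ be the \'etale algebra of the Galois set $\{D_1,\dots,D_n\}$. We adopt the notation of \S\ref{s:tech}. Let $\mathbf D_j$ be the sum of the $j$th orbit, and put $\mathbf D_0:=-K_X-\mathbf D_1-\dots-\mathbf D_r$. These classes define coordinates $t_0,\dots,t_r$ on $\VV:=\operatorname{Hom}(\Pic X,\RR)$, in which $-K_X$ is the linear form
$$
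b(\bt):=t_0+\dots+t_r.
$$
Let $\CC\subset\VV$ be dual to the effective cone. The \emph{chamber} of the marking is the part of $\CC$ where $t_1,\dots,t_r\geq0$. The chambers cover $\CC$. We give $\VV$ the Haar measure for which $\operatorname{Hom}(\Pic X,\ZZ)$ has covolume $1$, and the level sets of $b$ the induced measure. Since $X$ is rational, Peyre's constant is
$$
c_{X,H}=\alpha(X)\tau_H(X),\qquad\alpha(X)=\vol\{\bt\in\CC:b(\bt)=1\},
$$
where $\tau_H(X)$ is the Tamagawa volume of $X(\AA)$.

\subsection{Quotients}

Let $T_i$ be the tangent bundle of the $i$th factor of $Y_{\bar k}$, with its natural linearisation. For an even marking, let $\mathbf C$ be the sum of the $4/(n-1)$ lines above. Contracting them exhibits $X$ as the blow-up of a del Pezzo surface $X'$ in a closed point $Z$.

\begin{lemma}\label{l:even}
For an even marking there is a subgroup $G\subset\PGL_2$, an open set $Y'\subset Y$ and a $G$-torsor $\pi:Y'\to X'$, as follows.
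\begin{itemize}
\item If $n=2$ then $G=1$ and $Y'=Y$.
\item If $n=3$ then $G$ is a non-split torus. On $Y'$, each of its two fixed points occurs at most once among the coordinates.
\item If $n=5$ then $G=\PGL_2$. On $Y'$, no three coordinates coincide.
\end{itemize}
The map $\pi$ is surjective on points over any extension of $k$. We have $\mathbf D_0=(n-1)\mathbf C$, and $T_i$ gives rise to the class $D_i+\mathbf C$ on $X$. The measure on $\VV$ is
\begin{equation}\label{measure}
\frac{\tau(G)}{2^r(n-1)}\d t_0\cdots\d t_r,
\end{equation}
where $\tau(G)$ is the Tamagawa number of $G$.
\end{lemma}

\begin{proof}
The surface $X'$ has degree $8$, $6$ or $5$, and its rational points are dense. Its classes of conics are $F_i=(-K_X-D_i)/2$ for $i\leq n$. If $n=2$ it is a form of $\PP^1\times\PP^1$ with a rational point, and so equals $Y$. If $n=5$ the assertion is Skorobogatov's description of quintic del Pezzo surfaces \cite[\S3.1]{Sk}.

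If $n=3$ then $X'$ is the toric surface determined by the Galois action on its hexagon of lines. This action is given by $L$ and a quadratic algebra $k'$. The quotient $Y'/G$, for $G=R_{k'/k}\mathbb G_m/\mathbb G_m$, is the toric surface with the same action. If $k'$ were split then $X$ would be the blow-up of $\PP^2$ in five points, and the conic through them would give a line over $k$. Hence $G$ is not split.

For $n=3,5$, the twist of $\PP^1$ by a fibre of $\pi$ is a conic with a point over an algebra of odd degree, and so it is split. Since $H^1(\,\cdot\,,G)$ embeds in the Brauer group, the fibre has a point.

Forgetting $y_i$ gives the fibration with class $F_i$. Away from finitely many points, $T_i$ descends to the kernel of its differential. Its class is therefore $-K_{X'}-2F_i=D_i+\mathbf C$. The identity $\mathbf D_0=(n-1)\mathbf C$ is checked by intersecting with $K_X$ and the $D_i$.

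Finally, $Y\setminus Y'$ has codimension at least $2$ and $G$ has no non-trivial characters over $k$. Hence $\Pic X'$ is the group of linearisable classes in $\Pic Y=\ZZ^r$. This is all of $\ZZ^r$ if $n=2$, and the subgroup of even total degree otherwise. Its index is thus $1,2,2$ in the three cases, and these are the values of $\tau(G)$ \cite{W}. The sums of the $T_i$ over the orbits generate $2\ZZ^r$. As $\Pic X=\Pic X'\oplus\ZZ\mathbf C$, we obtain \eqref{measure}.
\end{proof}

Put $W:=\pi^{-1}(Z)$ and $Y^\circ:=\pi^{-1}(U)$. The point $Z$ lies on no line of $X'$, and a conic through a geometric point of $Z$ becomes a line on $X$. This gives the following two properties.
\begin{itemize}
\item[(W1)] Any $n-2$ coordinates define an open immersion on each geometric component of $W$.
\item[(W2)] A point of $Y$ sharing $n-1$ coordinates with a point of $W$ lies in $Y'\setminus Y^\circ$.
\end{itemize}
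When $n=5$ we have $W=G\theta$ for a generator $\theta$ of $L$.

For an odd marking the vector $(-1,\dots,-1)$ belongs to a line over $k$. Contracting the five lines $E_i$ that meet it gives $\PP^2$, with our line mapping onto a conic. We may therefore take the centres to be $(1:\theta_i:\theta_i^2)$, for a generator $\theta$ of $L$. If $\Lambda$ is the class of a line in $\PP^2$ and $E:=\sum E_i$, then
\begin{equation}\label{oddclasses}
D_i=\Lambda-E+2E_i,\qquad\mathbf D_0=2(E-\Lambda).
\end{equation}

\begin{lemma}\label{l:odd}
For an odd marking let $G=P_\theta$. Let $Y'\subset Y$ be the set on which at most one $y_i$ is infinite and no four of the finite points $(\theta_i,y_i)$ are collinear. Then there is a $G$-torsor $\pi:Y'\to X$, which is surjective on points over any extension of $k$. The bundle $T_i$ descends to $D_i$. The trivial bundle, linearised by the character $a$, descends to $\Lambda-E$.
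\end{lemma}

\begin{proof}
Let $f$ be the characteristic polynomial of $\theta$, and put $x_m:=\sum_i\theta_i^my_i/f'(\theta_i)$ for $0\leq m\leq2$. These forms identify $\PP(L/\langle1,\theta\rangle)$ with $\PP^2$, and they send the idempotents to the five centres. This gives the torsor over $X\setminus E$.

On the part where $y_1,\dots,y_4$ are finite, we may translate so that $y_1=y_2=0$. What remains is the quotient by $\mathbb G_m$ of an open set of triples $(y_3,y_4,y_5)$, with $(y_3,y_4)\neq(0,0)$ and $y_5\in\PP^1$. This is the blow-up of the fifth centre, with the other four removed, and $E_5$ is given by $y_5=\infty$. The other $E_i$ are treated in the same way. Surjectivity holds because $G$ is split solvable.

The function $x_0$ is an invariant rational section of the bundle linearised by $a$, and its divisor has class $\Lambda-E$. Likewise $x_0\,\partial/\partial y_i$ is an invariant rational section of $T_i$, with divisor class $\Lambda-E+2E_i$.
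\end{proof}

In the odd case we put $X'=X$, $Z=W=\emptyset$ and $Y^\circ=\pi^{-1}(U)$.

\subsection{Heights}

Choose admissible metrics on $\mathbf D_1,\dots,\mathbf D_r$ for one marking. Together with $H$ they define a logarithmic height $\bh:X(k)\to\VV$, with $b(\bh(x))=\log H(x)$. The effective cone is generated by the sums of the orbits of lines. Hence $\bh(U(k))$ lies within a bounded distance of $\CC$. We shall study
$$
N_\phi(\bt):=\sum_{x\in U(k)}\frac{\phi(\bh(x)-\bt)}{H(x)}.
$$
Until \S\ref{s:end} the function $\phi$ is bounded by $1$, is $1$-Lipschitz, and is supported in a fixed ball of $\VV$.

Fix a finite set of places $S$ containing the infinite ones. We take it so large that all the constructions above have good reduction outside $S$, that (W1) and (W2) persist, and that the metrics come from the resulting models. Give $G(\AA)$ a right Haar measure with $\vol G(\fo_\fp)=1$ for $\fp\notin S$. In the even case we take it to be the Tamagawa measure.

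Put $k_S:=\prod_{v\in S}k_v$. Choose a compactly supported function $\omega\geq0$ on $Y'(k_S)$, smooth at the infinite places and locally constant at the others, such that
$$
\int_{G(k_S)}\omega(gy)\d g=1\qquad(y\in Y'(k_S)).
$$
To find one, use the compactness of $X'(k_S)$ to construct a function whose orbital integrals are all positive, and divide by them.

For $v\in S$ let $e^{-\ell_v(y)}$ be the minimum of $1$ and the distance from $\pi(y)$ to $Z(k_v)$, with $\ell_v=0$ if $Z(k_v)$ is empty. Put $\ell:=\sum_{v\in S}\ell_v$. For $\fp\notin S$, the \emph{contact} of $y\in Y'(\fo_\fp)$ is the largest $e\geq0$ such that $y$ lies on $W$ modulo $\fp^e$.

A \emph{configuration} consists of $g\in G(\AA)$, an ideal $\fm\subset\fo$ coprime to $S$, a class $z\in W(\fo/\fm)$ and a point $y\in(Y'\setminus W)(k)$. In the odd case only $\fm=\fo$ occurs. We attach to it the vector
$$
\widetilde\bh:=\big(s_0,\bs(\gamma_{z,\fm}g,y)\big)\in\VV,\qquad
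s_0:=\begin{cases}(n-1)\log\n\fm,&\text{in the even case},\\2\log|a|,&\text{in the odd case}.\end{cases}
$$
Let $\fp\notin S$ and $m=v_\fp(\fm)$. The configuration is \emph{good} at $\fp$ if $gy$ lies in $Y'(\fo_\fp)$, has contact $m$, and is congruent to $z$ modulo $\fp^m$. Otherwise it is \emph{bad} at $\fp$.

If the configuration is good at every $\fp\notin S$, and $x=\pi(y)$, then
\begin{equation}\label{heights}
\bh(x)=\widetilde\bh+\bbe(gy),
\end{equation}
for a function $\bbe$ of the components at $S$ alone. To see this, take a non-zero rational vector in the fibre at $y$ of a linearised bundle. The metric pulled back from $X$ is $G$-invariant, so the height of $x$ can be computed after translating this vector by $g$. On $Y'(\fo_\fp)$ that metric agrees with the standard one. The standard metrics give $s_j(g,y)$ for the product of the $T_i$ over the $j$th orbit, and $-\log|a|$ for the bundle linearised by $a$. Finally, the places outside $S$ contribute $\log\n\fm$ to the height for $\mathbf C$. Now \eqref{heights} follows from \eqref{shift} and Lemmas \ref{l:even} and \ref{l:odd}.

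The local height for $\mathbf C$ at $v\in S$ is $\ell_v+O(1)$. Hence on the support of $\omega$ we have
\begin{equation}\label{beta}
|\bbe|\leq A\ell+O(1),\qquad b(\bbe)=-\ell+O(1).
\end{equation}
The inverse of the blow-up expands distances by $O(e^{\ell_v})$. Thus $\bbe$ has local Lipschitz constant $O(e^{A\ell})$ at the infinite places. At a finite $v\in S$ it is constant on classes to a modulus of norm $O(e^{\ell_v})$.

Since $G(k)$ acts freely on $Y^\circ(k)$ with quotient $U(k)$, unfolding gives
\begin{equation}\label{unfold}
\sum_{x\in U(k)}F(x)=\sum_{\fm,z}\int_{[G]}\sum_{\substack{y\in Y^\circ(k)\\\text{good}}}\omega(gy)F(\pi(y))\d g
\end{equation}
for any finitely supported $F$.

\section{Reducing the range of summation}

We shall need an upper bound of the right order, which also disposes of the points close to $\mathbf C$ at $S$. In the even case
$$
\#W(\fo/\fp^m)=\#Z(\fo/\fp)\,q^{(n-2)m}\big(1+O(q^{-1})\big)
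$$
for $m\geq1$. Comparison with the zeta function of the field $k(Z)$ therefore gives
\begin{equation}\label{mass}
\sum_{\n\fm\leq R}\#W(\fo/\fm)\prod_{\fp\mid\fm}(1+\kappa q^{-1/2})\ll_\kappa R^{n-1},
\end{equation}
for any $\kappa\geq0$.

\begin{lemma}\label{l:upper}
Fix any marking, and let $\bt\in\VV$ and $Q\geq1$. The number of $x\in U(k)$ with $\bh(x)=\bt+O(1)$ and $\ell\geq\log Q$ is
$$
\ll Q^{-1/2}e^{t_0}\prod_{j=1}^r(1+e^{t_j}).
$$
In particular $N_\phi(\bt)\ll1$ for all $\bt$, and $N_{U,H}(B)\ll B(\log B)^r$.
\end{lemma}

\begin{proof}
We use \eqref{unfold}. In the odd case $\ell=0$, and $g$ is confined to the set $2\log|a|=t_0+O(1)$, which has measure $O(e^{t_0})$. The bound then follows from Lemma \ref{l:gap}.

In the even case fix the integer parts $l_v$ of the $\ell_v$, and let $l$ be their sum. By \eqref{mass} there are $O(e^{t_0-(n-1)l})$ choices for $(\fm,z)$. At each $v\in S$ the point $gy$ lies in one of $O(e^{(n-2)l_v})$ balls of radius $e^{-l_v}$. Given these balls, we extend $\gamma_{z,\fm}$ to an element $\gamma\in\GG(\AA)$. At $v$ it is an isometry taking the centre of the ball to $0$, followed by multiplication by an element of $k_v$ of size $\asymp e^{l_v}$. Then
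$$
s_j(\gamma g,y)=s_j(g,y)-n_j(\log\n\fm+l)+O(1)=t_j+O(1).
$$
By Lemma \ref{l:gap} the contribution is $O(e^{t_0-l}\prod_j(1+e^{t_j}))$. We now sum over the $l_v$.

For the bound $N_\phi(\bt)\ll1$ we choose a marking with $t_1,\dots,t_r\geq0$. The last assertion follows on covering $\CC$ by unit balls.
\end{proof}

\section{Removing the coprimality conditions}

The condition that a configuration be good at $\fp$ depends only on $\fm$, $z$ and the class of $w:=\gamma_{z,\fm}gy$ modulo $\fp$. If $\fp\nmid\fm$ it says that $w$ lies in $Y'\setminus W$. If $\fp\mid\fm$ it says that $w$ has finite coordinates and avoids an affine subspace of codimension $2$. The proportion of bad classes is therefore
\begin{equation}\label{density}
O(q^{-2})\ \text{ if }\fp\nmid\fm,\qquad O(q^{-1})\ \text{ if }\fp\mid\fm.
\end{equation}

To remove this condition we compare bad configurations with good ones. Let $\fp\notin S$, and let $y\in Y'(\fo_\fp)$ have finite contact $e$. In the odd case we assume that no $y_i$ equals $\infty$. For $\gamma\in\GG(k_\fp)$, let $J(\gamma,y)$ be the factor by which $\gamma$ divides the product of the heights of $y$. Consider triples $(g,m,z)$ with $g\in G(k_\fp)$ and $z\in W(\fo/\fp^m)$. Put
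$$
\Delta:=\begin{cases}q^{-e-(n-1)m}J(\gamma_{z,\fp^m}g,y),&\text{in the even case},\\|a|^{-2}J(g,y),&\text{in the odd case}.\end{cases}
$$
Since $\pi$ is a torsor, we have $gy\in Y'(\fo_\fp)$ exactly when $g\in G(\fo_\fp)$. The good triples therefore have total measure $1$, and $\Delta=1$ on them. Passing from a good triple to any other multiplies $e^{-b(\widetilde\bh)}$ by $\Delta$. We call $y$ \emph{generic} if its reduction lies in $Y^\circ$.

\begin{lemma}\label{l:local}
We have $\Delta\leq q^{-1}$ for every bad triple. The integral of $\Delta$ over the bad triples is $O(q^{-1})$, and it is $O(q^{-2})$ if $y$ is generic.
\end{lemma}

\begin{proof}
All coordinates are taken in an unramified splitting field.

\emph{The even case.} We first prove the same bounds for $J(g,y)$, with $g$ ranging over the complement of $G(\fo_\fp)$. If $n=3$ we may suppose that $G$ splits at $\fp$ and acts by $y\mapsto ay$. Then $J(g,y)\leq\min\{|a|,|a|^{-1}\}$, and for generic $y$ it is the cube of this minimum. This is satisfactory.

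If $n=5$, the non-trivial cosets of $G(\fo_\fp)$ correspond to points of $\PP^1(\fo/\fp^\nu)$ with $\nu\geq1$. By \eqref{shift} we have $J(g,y)=q^{-5\nu+2\sum f_i}$, where $f_i\leq\nu$ is the order to which $y_i$ agrees with the point. At most two of the $f_i$ are positive, and at most one is if $y$ is generic. There are $O(q^{\nu-f})$ points with $\max f_i=f$. The sum for given $\nu$ is therefore $O(q^{-\nu})$ in general and $O(q^{-3\nu})$ for generic $y$, and each term is at most $q^{-\nu}$.

Now fix $g$ and $m\geq1$. Let $m\geq e_1\geq\dots\geq e_n$ be the orders to which the coordinates of $gy$ and $z$ agree, after renumbering. By \eqref{shift},
$$
\Delta=J(g,y)\,q^{-e-3m+2e_{n-1}+2e_n}\prod_{i\leq n-2}q^{-2(m-e_i)}.
$$
We count the $z$ with given $e_1,\dots,e_{n-2}$ by lifting one power of $\fp$ at a time. By (W1), the lifts from $\fp^s$ to $\fp^{s+1}$ lie on a variety of bounded degree and of dimension $\#\{i\leq n-2:e_i\leq s\}$. This variety is an affine space when $s\geq1$. Hence there are $O(\prod_{i\leq n-2}q^{m-e_i})$ such $z$, and the last product in $\Delta$ has sum $O(1)$ over all $z$.

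If $g\notin G(\fo_\fp)$, or if $y$ is generic, then $e_{n-1}=0$ by (W2). The sum over $m\geq1$ and $z$ is then $O(q^{-3}J(g,y))$. In the remaining case $J(g,y)=1$ and $e_n\leq\min\{m,e\}$, so that
$$
-e-3m+2e_{n-1}+2e_n\leq-|m-e|.
$$
For a bad triple with $m=e$ we have $e_n<m$, and the left side is at most $-2$. Finally, $\Delta=q^{-e}J(g,y)$ when $m=0$. These estimates prove the lemma in the even case.

\emph{The odd case.} Write the action as $w_i=ay_i+c_0+c_1\theta_i$, so that the measure is $\d^\times a\d\bc$. With $|a|=q^\nu$ and $[w]:=\max\{1,|w|\}$, we have
$$
\Delta=q^{3\nu}\prod_{i=1}^5[y_i]^2[w_i]^{-2}.
$$
The $\theta_i$ are distinct modulo $\fp$. Hence $|c_0+c_1\theta_i|=\|\bc\|$ for at least four values of $i$. Moreover, for $i\neq i'$, the set of $\bc$ with $|w_i|\leq q^s$ and $|w_{i'}|\leq q^{s'}$ has measure at most $q^{s+s'}$. It follows that $\int[w_i]^{-2}[w_{i'}]^{-2}\d\bc\ll1$. Below, $\Pi$ denotes a product of two such factors.

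Suppose that every $y_i$ is integral. If $\nu<0$ then $\Delta\leq q^{3\nu}\Pi$. If $\nu>0$, the indices with $|w_i|<q^\nu$ give collinear points modulo $\fp$. There are at most three of them, and at most two if $y$ is generic. Thus $\Delta\leq q^{-\nu}\Pi$, or $\Delta\leq q^{-3\nu}\Pi$ respectively. If $\nu=0$ then $\|\bc\|>1$ and $\Delta\leq\|\bc\|^{-8}$. All of these bounds are satisfactory.

Otherwise $y$ is not generic. Say $|y_5|=q^f>1$, the other coordinates being integral. If $|w_5|\geq q^{\nu+f}$ then $\Delta\leq q^\nu\prod_{i\leq4}[w_i]^{-2}$. The same reasoning gives $\Delta\leq q^{-|\nu|}\Pi$ for $\nu\neq0$, and $\Delta\leq\|\bc\|^{-6}$ for $\nu=0$. If $|w_5|<q^{\nu+f}$ then $\|\bc\|\geq q^{\nu+f}$, and so three of $w_1,\dots,w_4$ have size at least $q^{\nu+f}$. This gives $\Delta\leq q^{-f-3|\nu+f|}\Pi$, which completes the proof.
\end{proof}

Fix $0<\ve\leq1/2$. In what follows $b=b(\bt)$ is large and $2\leq Q\leq e^b$. We write $\LL$ for a quantity of the form $\exp(O(b^\ve))$. Let $\chi$ be the continuous function of $\ell$ which equals $1$ up to $\log Q$, vanishes beyond $1+\log Q$, and is linear in between. For square-free $\fq$ coprime to $S$, let $\mathbf1_\fq(w)$ detect that $w$ is bad at every prime dividing $\fq$. Put
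$$
\psi(w,\bs):=\mathbf1_\fq(w)\chi(w)\omega(w)e^{-b(\bbe(w))}\phi\big((s_0-t_0,\bs)+\bbe(w)\big).
$$
This function depends on $\fq,\fm,z$ and $s_0$. By \eqref{beta} it vanishes unless
\begin{equation}\label{range}
|s_0-t_0|\leq A\log Q+O(1).
\end{equation}
On separating the values of $\ell_v$ at the finite places of $S$, we see that it is a sum of $O(Q)$ functions of complexity $O(Q^A)$.

\begin{lemma}\label{l:sieve}
With $\bu=(t_1,\dots,t_r)$, we have
\begin{multline}\label{sieved}
N_\phi(\bt)=\sum_{\n\fq\leq Q}\mu(\fq)\sum_{\fm,z}\int_{[G]}e^{-s_0}\Sigma(\gamma_{z,\fm}g;\psi,\bu)\d g\\
+O\Big(\LL Q^{-\ve}\prod_{j=1}^r(1+e^{-t_j})\Big).
\end{multline}
\end{lemma}

\begin{proof}
Lemma \ref{l:upper} allows us to insert $\chi$. By \eqref{heights}, \eqref{unfold} and M\"obius inversion we then arrive at the displayed sum, taken over all $\fq$.

For the terms with $\n\fq>Q$ we take absolute values, insert the factor $(\n\fq/Q)^\ve$, and reverse the unfolding. Since $\Delta\leq1$ at every prime, only points with $H(x)\ll e^b$ appear. By Lemma \ref{l:local} the total is
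$$
\ll Q^{-\ve}\sum_{\substack{x\in U(k)\\H(x)\ll e^b}}\frac1{H(x)}\prod_{\fp}\big(1+O(q^{\ve-1})\big),
$$
where the product is over the primes $\fp\notin S$ at which $x$ reduces to a point on a line. The sum of the $16$ lines has class $-4K_X$, so the product of the norms of these primes is $O(H(x)^4)$. The product in the display is therefore at most $\LL$. Lemma \ref{l:upper} now completes the proof.
\end{proof}

\section{Lattice point counting}

Let $\MM_\phi(\bt)$ denote the sum in \eqref{sieved} with $I(\psi)$ in place of $\Sigma$. To compare the two we must know that the lattices are seldom very skew. When $n\leq3$ this is deduced from the upper bound for $X$ itself.

\begin{lemma}\label{l:average}
For an even marking and $R\geq1$, we have
$$
\sum_{R\leq\n\fm<2R}\sum_z\int_{[G]}\lambda_j(\gamma_{z,\fm}g)^{-\vartheta}\d g\ll R^{n-1}(\log3R)^{O(1)}.
$$
\end{lemma}

\begin{proof}
For $n=5$ this follows from Lemma \ref{l:nondiv} and \eqref{mass}. Let $n\leq3$. Then $W(k)$ is empty. Also $Y'(k)=Y(k)$, since for $n=3$ the two fixed points of $G$ are conjugate and so occur equally often among the coordinates of a rational point. A rational point on a line of $X$ lies on a conjugate line too, so $X(k)\setminus U(k)$ is finite.

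We claim that the configurations with $e^{b(\widetilde\bh)}\leq B$, taken modulo $G(k)$, have measure $O(B(\log(3+B))^{O(1)})$. No condition is imposed here at $S$. By \eqref{heights} and \eqref{beta}, a configuration above $x$ satisfies
$$
e^{-b(\widetilde\bh)}\ll H(x)^{-1}\prod_v\Delta_v.
$$
Here $\Delta_\fp$ is as in Lemma \ref{l:local} for $\fp\notin S$. For $v\in S$ we have put $\Delta_v=J(g,y')$, where $y'$ is a point above $x$ in the support of $\omega$ and $g$ ranges over $G(k_v)$. This function of $g$ is bounded and has bounded integral. Indeed, either $G(k_v)$ is compact, or it acts by $y\mapsto ay$ and $\Delta_v\ll\min\{|a|_v,|a|_v^{-1}\}$. By Lemma \ref{l:local}, we must have $H(x)\ll B$, and all bad primes have $q\ll B$. The measure is therefore
$$
\ll B\sum_{H(x)\ll B}\frac1{H(x)}\prod_{q\ll B}\big(1+O(q^{-1})\big),
$$
and the claim follows from Lemma \ref{l:upper}.

Suppose that $\lambda_j(\gamma_{z,\fm}g)<\eta\leq1$. By Lemma \ref{l:gap} there is a point $y\in Y(k)$ for which $e^{b(\widetilde\bh)}\ll\eta R^{n-1}$. Such triples $(\fm,z,g)$ thus have measure $O(\eta R^{n-1}(\log3R)^{O(1)})$. We sum over dyadic $\eta$ and use \eqref{mass} for the remaining triples.
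\end{proof}

For $1\leq j\leq r$, let $\bv_j\in\VV$ be the coordinate vector in the direction of $t_j$. Put $t_j^*:=t_j$ for an even marking. For an odd marking put
$$
t_j^*:=\min\{t_j,\ t_j+n_jt_0/2\},\qquad\bv_0:=(-2,n_1,\dots,n_r).
$$
By \eqref{oddclasses}, the form $t_j+n_jt_0/2$ is twice the sum of an orbit of the $E_i$. Hence $t_j^*>0$ in the interior of the chamber. We say that $\phi$ has \emph{mean zero along} $\bv$ if its integral over every line parallel to $\bv$ vanishes.

\begin{lemma}\label{l:chamber}
Let $\bt$ lie in the chamber of the marking. Then
$$
N_\phi(\bt)=\MM_\phi(\bt)+O\big(\LL Q^{-\ve}+\LL Q^Ae^{-\delta\min_jt_j^*}\big).
$$
If $\phi$ has mean zero along $\bv_j$ for some $j\geq1$, then $N_\phi(\bt)\ll\LL Q^{-\ve}+\LL Q^Ae^{-\delta t_j^*}$.
\end{lemma}

\begin{proof}
Insert Lemma \ref{l:count} into \eqref{sieved}, taking $\delta\leq\vartheta$. It remains to integrate $e^{-s_0}\lambda_j^{-\delta}$ over the range \eqref{range}. We use Lemma \ref{l:average} for this in the even case. In the odd case we use H\"older's inequality and Lemma \ref{l:nondiv}, noting that $e^{-s_0}\d g$ is a multiple of $\d^\times a\d\bc$ and that $|a|\asymp e^{t_0/2}$.
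\end{proof}

When $n=5$ there are two kinds of range in which all the $t_j^*$ are small. The first surrounds the central ray. The second arises from points of $\PP^2$ that have little contact with the five centres.

\begin{lemma}\label{l:special}
Let $n=5$ and $\ve=1/2$.
\begin{enumerate}
\item If the marking is even and $|t_j|\leq\frac1{20}\log Q$ for $1\leq j\leq r$, then
$$
N_\phi(\bt)=\MM_\phi(\bt)+O\big(\LL Q^{-1/4}+Q^Ae^{-\delta b}\big).
$$
\item Let $\bt$ lie in the chamber of an odd marking, with $t_j+n_jt_0/2\leq\log Q$ for $1\leq j\leq r$. If $\phi$ has mean zero along $\bv_0$, then
$$
N_\phi(\bt)\ll\LL Q^{-1/2}+Q^Ae^{-\delta b}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case we absorb the translation by $\bu$ into $\psi$, which keeps the complexities $O(Q^A)$. By \eqref{range} we have $\n\fm\gg Q^{-A}e^{b/4}$. We apply Lemma \ref{l:equi} to each integral in \eqref{sieved}, and sum the errors using \eqref{mass}.

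In the second case $b\leq-3t_0/2+5\log Q$, and so $|a|\ll Q^2e^{-b/3}$. Since $N_\phi(\bt)\ll1$, we may assume that $Q$ is at most a small power of $e^b$. The points of $Y^\circ(k)$ belong to $L$. Write $w=g(a,\bc)y\in\AA_L$, and let $\mathbf e(w)\in\RR_{\geq0}^r$ consist of the values of $2\log\|(w,1)\|$ for the $r$ factors. Then
$$
\widetilde\bh=(0,\mathbf e(w))-(\log|a|)\bv_0.
$$
It follows that $\Sigma=|a|^5\sum_{y\in Y^\circ(k)}F_a(w)$, where
$$
F_a(w):=\mathbf1_\fq(w)\omega(w)e^{-b(\bbe(w))-\langle\mathbf e(w)\rangle}\phi\big(\widetilde\bh+\bbe(w)-\bt\big).
$$
On the support of $F_a$ every entry of $\mathbf e(w)$ is at most $\log Q+O(1)$. Thus $F_a$ is invariant under $\fn\widehat\OO_L$, for an ideal with $\n\fn\ll Q$, and is supported on $O(Q^A)$ of its cosets. At infinity its Lipschitz constant and the radius of its support are $O(Q^A)$.

In each coset $w_\infty$ runs over a translate of a lattice with a basis of length $O(Q^A|a|^\delta)$, because $\AA^\times/k^\times$ is compact modulo the norm. The omitted $y$ lie on a hypersurface. Comparing sums with integrals, as in Lemma \ref{l:count}, we obtain
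$$
\Sigma=\int_{\AA_L}F_a(w)\d w+O(Q^A|a|^\delta).
$$
For each $w$ the integral of $F_a(w)$ over $a\in\AA^\times/k^\times$ vanishes, by the hypothesis on $\phi$. Only the error terms in \eqref{sieved} remain.
\end{proof}

\section{The main term and Peyre's constant}

\begin{lemma}\label{l:main}
For an even marking and $t_0\geq0$, we have
$$
\MM_\phi(\bt)=\tau_H(X)\int_\VV\phi+O\big(Q^{-1/2}+Q^Ae^{-\delta t_0}\big).
$$
For an odd marking we have $\MM_\phi(\bt)=\kappa\int_\VV\phi+O(Q^{-1/2})$, with a constant $\kappa$ independent of $\bt$, $\phi$ and $Q$.
\end{lemma}

\begin{proof}
In the odd case the integrations over $a$ and $\bs$ produce a multiple of $\int\phi$. By \eqref{density} the sum over $\fq$ converges, with tail $O(Q^{-1/2})$. This proves the second assertion.

Now let the marking be even. Write $\tau_Y=\tau_S\times\tau^S$, according to the places in $S$ and outside it, and put $\d\nu:=\omega e^{-b(\bbe)}\d\tau_S$. Since $W$ has codimension $2$, it follows from \eqref{beta} that $\nu$ is finite and that $\int(1-\chi)\d\nu\ll Q^{-1/2}$. For a fixed point of $Y(k_S)$, the support of $\phi$ confines $\log\n\fm$ to an interval of bounded length. By \eqref{density} and \eqref{mass}, we may therefore complete the sum over $\fq$ with error $O(Q^{-1/2})$. The result is
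\begin{equation}\label{completed}
\frac{\tau(G)}{2^r}\int\chi\sum_\fm\sigma(\fm)\,\overline\phi\big((n-1)\log\n\fm-t_0+\beta_0\big)\d\nu.
\end{equation}
Here $\beta_0$ is the zeroth coordinate of $\bbe$, and
$$
\overline\phi(u):=\int_{\RR^r}\phi(u,\bs)\d\bs,\qquad
\sigma(\fm):=(\n\fm)^{1-n}\sum_z\tau^S\{w\text{ good for }\fm,z\}.
$$

Let $\varpi_\fp(m)$ be the volume of the set of points of $X(k_\fp)$ with contact $m$, for the local Tamagawa measure without convergence factor. It is $q^m$ times the corresponding volume in $X'(k_\fp)$. Hence
$$
\varpi_\fp(0)=q^{-2}\#(X'\setminus Z)(\fo/\fp),\qquad
\varpi_\fp(m)=\#Z(\fo/\fp)(1-q^{-2})q^{-m}\quad(m\geq1).
$$
The map $\gamma_{z,\fp^m}$ expands volumes by $q^{nm}$ on the class of $z$. Apart from the convergence factor of $\tau_Y$, the factor of $\sigma(\fm)$ at $\fp$ is therefore
\begin{equation}\label{factor}
q^{2-n}\#G(\fo/\fp)\,\varpi_\fp(v_\fp(\fm)).
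\end{equation}
It follows that $\sum\sigma(\fm)(\n\fm)^{-s}$ is the product of $\zeta_{k(Z)}(1+s)$ and a Dirichlet series which converges absolutely for $\Re s>-1/2$. Let $\kappa_0$ be its residue at $s=0$. The classical count of ideals in $k(Z)$ shows that the sum in \eqref{completed} is
$$
\frac{\kappa_0}{n-1}\int_\RR\overline\phi+O(Q^Ae^{-\delta t_0}).
$$
By \eqref{measure}, the lemma holds with $\kappa_0\int\d\nu$ in place of $\tau_H(X)$.

It remains to see that these numbers agree. An invariant volume form on $G$ identifies $\pi^*K_X$ with $K_Y$ over $Y^\circ$. By the derivation of \eqref{heights}, the ratio of the two anticanonical metrics at $S$ is $e^{-b(\bbe)}$. Hence, apart from normalising factors, $e^{-b(\bbe)}\tau_S$ is the product of the local Tamagawa measures on $X$ and the measure given by the volume form on the fibres. Formula \eqref{factor} is the same statement at $\fp\notin S$.

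The function $\omega\prod_{\fp\notin S}\mathbf1_{Y'(\fo_\fp)}$ has integral $1$ on each adelic fibre, for the Tamagawa measure of $G$. Thus $\kappa_0\int\d\nu$ is the product of the local volumes of $X$. Its normalising factors are those of $\tau_Y$ and $\zeta_{k(Z)}$, divided by those of $G$. Let $\widehat G$ be the geometric character group of $G$. The exact sequence
$$
0\to\widehat G\to\Pic X'_{\bar k}\to\Pic Y_{\bar k}\to0
$$
gives $L(s,\Pic X_{\bar k})=\zeta_{k(Z)}(s)\zeta_L(s)L(s,\widehat G)$, so the convergence factors are Peyre's. The powers of the discriminant of $k$ agree as well, since $\dim Y-\dim G=2$.
\end{proof}

\section{Completion of the proofs}\label{s:end}

Split $\VV$ as $\RR\times\ker b$, and fix a smooth compactly supported function $\phi_1$ on $\ker b$ with integral $1$. Given a smooth function $f$ supported in $[-2,2]$, take $\phi=f\otimes\phi_1$. Then
\begin{equation}\label{slice}
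S_f(b):=\sum_{x\in U(k)}\frac{f(\log H(x)-b)}{H(x)}=\int_{b(\bt)=b}N_\phi(\bt).
\end{equation}
The integrand vanishes unless $\bt$ is within a bounded distance of $\CC$.

With $f_0(u):=e^u\mathbf1_{(-1,0]}(u)$ and $B=e^b$, we have
\begin{equation}\label{dyadic}
N_{U,H}(B)-N_{U,H}(B/e)=BS_{f_0}(b).
\end{equation}
For small $\eta>0$ we can choose smooth functions $f_-\leq f_0\leq f_+$, with $\int(f_+-f_-)\ll\eta$ and with $m$th derivatives $O_m(\eta^{-m})$.

\subsection{Proof of Theorem \ref{t2}}

Here $n=5$, and we take $\ve=1/2$. Collect the vectors $\bv_j$ from all the markings, including $\bv_0$ for the odd ones. The form $b$ is positive on each of them, so we may rescale them to have $b(\bv)=1$. Let $\mathcal D$ be the product of the corresponding directional derivatives, and let $m$ be its order. Then $\mathcal D\phi$ has mean zero along each of these vectors. We claim that
\begin{equation}\label{flat}
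N_{\mathcal D\phi}(\bt)\ll\|\phi\|_{C^{m+1}}e^{-\delta b}.
\end{equation}

After a bounded translation of $\phi$ we may assume that $\bt$ lies in a chamber. Let $\eta_0>0$ be small in terms of $[k:\QQ]$. If some $t_j^*$ exceeds $\eta_0b$, we apply Lemma \ref{l:chamber} with $Q$ a small power of $e^{\eta_0b}$. If $|t_j|\leq\eta_0b$ for all $j\geq1$, the same holds for every marking. We then use an even one, and apply Lemmas \ref{l:special}(1) and \ref{l:main} with $Q=e^{20\eta_0b}$. This shows that
\begin{equation}\label{centre}
N_{\phi'}(\bt)=\tau_H(X)\int_\VV\phi'+O(e^{-\delta b})
\end{equation}
for any $\phi'$ normalised as in \S\ref{s:par}, and we have $\int\mathcal D\phi=0$. In the remaining case the marking is odd, $t_0<0$, and $t_j+n_jt_0/2\leq\eta_0b$ for all $j$. Here Lemma \ref{l:special}(2) applies with $Q=e^{\eta_0b}$. This proves \eqref{flat}.

To differentiate \eqref{slice} with respect to $b$, we may differentiate the integrand along any vector with $b(\bv)=1$. Hence \eqref{flat} gives $S_f^{(m)}(b)\ll\|f\|_{C^{m+1}}e^{-\delta b}$. Integrating $m$ times from infinity, we find a polynomial $P_f$ such that
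\begin{equation}\label{poly}
S_f(b)=P_f(b)+O\big(\|f\|_{C^{m+1}}e^{-\delta b}\big).
\end{equation}

Write $(F\star f)(b):=\int F(b+u)f(u)\d u$, and fix $f_1$ with integral $1$. The operator $F\mapsto F\star f_1$ is invertible on polynomials, so $P_{f_1}=P_0\star f_1$ for a polynomial $P_0$. The definition of $S_f$ gives $S_f\star f_1=S_{f_1}\star f$. Hence $P_f=P_0\star f$ for every $f$. We now apply \eqref{poly} to $f_\pm$, with $\eta$ a small negative power of $B$. By \eqref{dyadic},
$$
N_{U,H}(B)-N_{U,H}(B/e)=\int_{b-1}^be^uP_0(u)\d u+O(B^{1-\delta}).
$$
Summing this for $B,B/e,B/e^2,\dots$ gives $N_{U,H}(B)=BP(\log B)+O(B^{1-\delta})$, where $P+P'=P_0$.

Finally we determine the leading term. Fix $\bt$ in the interior of a chamber and let $T\to\infty$. We apply Lemmas \ref{l:chamber} and \ref{l:main}, with $Q$ a sufficiently small power of $e^T$. They show that $N_\phi(T\bt)$ tends to $\tau_H(X)\int\phi$ for an even marking, and to $\kappa\int\phi$ for an odd one. The ray $t_1=\dots=t_r=0$ lies in the interior of $\CC$, since $-K_X$ is ample. The cone on which \eqref{centre} holds therefore meets the interior of every chamber, and so $\kappa=\tau_H(X)$. By Lemma \ref{l:upper} and dominated convergence in \eqref{slice},
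$$
\lim_{b\to\infty}b^{-r}S_f(b)=\alpha(X)\tau_H(X)\int f.
$$
Thus $P_0$ and $P$ have degree $r=\rho-1$ and leading coefficient $c_{X,H}$. \qed

\subsection{Proof of Theorem \ref{t1}}

By Theorem \ref{t2} we may assume that $n\leq3$, so that every marking is even. Let $\ve<1/2$, and take $f=f_\pm$ with $\eta=1/b$. Then $\phi$ is bounded and has Lipschitz constant $O(b)$.

Suppose that $\bt$ lies in a chamber and that $t_0,\dots,t_r\geq b^{2\ve}$. We apply Lemmas \ref{l:chamber} and \ref{l:main} to a suitable multiple of $\phi/b$, with $\log Q$ a small multiple of $b^{2\ve}$. This gives
$$
N_\phi(\bt)=\tau_H(X)\int f+O(b^{-1}).
$$
The remaining part of the support in \eqref{slice} has measure $O(b^{r-1+2\ve})$, and there $N_\phi(\bt)\ll1$ by Lemma \ref{l:upper}. Hence
$$
S_{f_0}(b)=c_{X,H}(1-e^{-1})b^r+O(b^{r-1+2\ve}).
$$
We insert this into \eqref{dyadic}, sum as before, and replace $\ve$ by $\ve/2$. \qed

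\end{document}
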